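\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bc}{\mathbb C}
\newcommand{\bp}{\mathbb P}
\newcommand{\bq}{\mathbb Q}
\newcommand{\br}{\mathbb R}
\newcommand{\bz}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathbf e}
\newcommand{\la}{\mathsf a}
\newcommand{\lb}{\mathsf b}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Toda systems and unitary monodromy}
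\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $SU(n)$ Toda systems on the sphere, for every $n$ and any number $m\geq 3$ of singular sources. First, we show that a system with noncritical strengths has a solution whenever an explicit integer is nonzero. Then we show that the necessary condition coming from unitary monodromy is almost sufficient: among strengths with given generic fractional parts, it can fail to be sufficient only on an algebraic hypersurface. For rigid irreducible monodromy there is no exception. Finally, we classify all solutions in the hypergeometric cases of Lin, Nie and Wei, for every $n$, with no reality assumption and with reducible monodromy allowed.
\end{abstract}

\maketitle

\section{Introduction}

Solutions of the $SU(n)$ Toda system describe multivalued holomorphic curves in $\bp^{n-1}$ with unitary monodromy \cite{Dol,JW}. For $n=2$ they are metrics of constant curvature one, and the singular sources are cone points. The basic existence question is which strengths of the sources can occur.

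For $n=2$ and three sources on the sphere, the answer is given in \cite{Ere,FKKRUY}. For more sources, Chen and Lin \cite{CL} computed the Leray--Schauder degree, and Mondello and Panov \cite{MP} showed that the strict monodromy inequalities suffice if the positions of the sources are not prescribed. For general $n$, two sources were treated in \cite{LWY}. Lin, Nie and Wei \cite{LNW} constructed solutions with three sources, one of which has a special form, from hypergeometric equations. The works \cite{HLW,HWY} allow many sources but require small total masses. Recently Lee, Li, Wei, Yang and Zhang \cite{LLWYZ} computed the degree of the singular $SU(3)$ system. The purpose of this paper is to prove existence theorems for all $n$ that need neither special nor small data, and to complete the hypergeometric case.

Let $n\geq2$ and $m\geq3$. Let $P_1,\dots,P_{m-1}\in\bc$ be distinct, and let $P_m=\infty$. With $(a_{il})$ the Cartan matrix of $SU(n)$, we consider, for $1\leq i\leq n-1$,
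\begin{equation}\label{toda}
\begin{cases}
\displaystyle \Delta u_i+4\sum_{l=1}^{n-1}a_{il}e^{u_l}=4\pi\sum_{j=1}^{m-1}\gamma_{j,i}\delta_{P_j}, & \gamma_{j,i}>-1,\\
u_i(z)=-2\gamma_{m,i}\log|z|+O(1)\quad\text{near }\infty, & \gamma_{m,i}>1.
\end{cases}
\end{equation}
Put $t_j=z-P_j$ and $\epsilon_j=1$ for $j<m$, and $t_m=1/z$ and $\epsilon_m=-1$. As usual (see \cite[\S2]{LNW}), a solution is smooth away from the sources, and $u_i-2\gamma_{j,i}\log|t_j|$ is bounded near $P_j$. Using the inverse $(a^{il})$ of the Cartan matrix, set
$$
U_i=\sum_l a^{il}u_l,\qquad \gamma_j^i=\sum_l a^{il}\gamma_{j,l},\qquad \gamma_j^0=\gamma_j^n=0.
$$
Integration gives $\int_{\br^2} e^{u_i}=\pi\sigma_i$, where $\sigma_i=\sum_j\gamma_j^i$. The \emph{exponents} of \eqref{toda} form the $m\times n$ array $\rho$ with
\begin{equation}\label{rho}
\rho_{j,i}=\gamma_j^{i-1}-\gamma_j^i+\epsilon_j(i-1).
\end{equation}
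Its rows increase strictly, since $\rho_{j,i+1}-\rho_{j,i}=\gamma_{j,i}+\epsilon_j$. We write $|\rho|$ for the sum of all entries of an array, $\ee(x)=e^{2\pi\ii x}$, and
$$
s=m-2,\qquad d=s\binom n2-n+1,\qquad \cR_n=\Big\{\rho\in\br^{m\times n}: |\rho|=s\binom n2\Big\}.
$$
The array \eqref{rho} lies in $\cR_n$. This is the Fuchs relation, and $d$ is the number of accessory parameters of a Fuchsian equation with these exponents.

A \emph{unitary tuple} for $\rho$ consists of $M_1,\dots,M_m\in U(n)$ such that $M_1\cdots M_m=1$ and $M_j$ has eigenvalues $\ee(\rho_{j,1}),\dots,\ee(\rho_{j,n})$. The monodromy of a solution of \eqref{toda} is such a tuple. The existence of a unitary tuple is decided by finitely many linear inequalities in the eigenvalue angles, due to Agnihotri and Woodward \cite{AW} and Belkale \cite{Bel}.

\begin{definition}
A \emph{selection of size $r$}, where $1\leq r<n$, is a list $I=(I_1,\dots,I_m)$ of $r$-element subsets of $\{1,\dots,n\}$. Put $\rho(I)=\sum_j\sum_{i\in I_j}\rho_{j,i}$. We call $\rho$
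\begin{enumerate}
\item \emph{generic} if $\rho(I)\notin\bz$ for every selection $I$;
\item \emph{noncritical} if $s\binom r2-\rho(I)\notin\bz_{\geq0}$ for every $r$ and every $I$ of size $r$;
\item \emph{regular} if every unitary tuple for $\rho$ acts irreducibly on $\bc^n$.
\end{enumerate}
\end{definition}

The nongeneric arrays form a locally finite union of hyperplanes. A generic array is noncritical. It is also regular, as one sees by taking determinants on an invariant subspace.

To any real $m\times n$ array we attach the formal series
\begin{equation}\label{G}
G_\rho(y_1,\dots,y_n)=\prod_{j=1}^m\det\big(y_a^{\rho_{j,b}}\big)_{1\leq a,b\leq n}\ \prod_{a<b}(y_b-y_a)^{-s},
\end{equation}
where $(y_b-y_a)^{-s}=y_b^{-s}(1-y_a/y_b)^{-s}$ is expanded in powers of $y_a/y_b$. The \emph{$r$th height} of a monomial $y^\nu$ is $\nu_1+\dots+\nu_r$. For $\rho\in\cR_n$, let $D(\rho)$ be the sum of the coefficients in $G_\rho$ of the monomials whose $r$th height is negative for all $1\leq r<n$. This is a finite sum of integers.

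\begin{theorem}\label{thm-exist}
If the exponents $\rho$ are noncritical and $D(\rho)\neq0$, then \eqref{toda} has a solution for every position of the sources.
\end{theorem}

For $n=2$ and $n=3$, the integer $D(\rho)$ is the value of the degree formulas of \cite{CL} and \cite{LLWYZ} for our system. Those papers use blow-up analysis and treat arbitrary closed surfaces and mass parameters, which we do not. For $n\geq4$ we know of no earlier criterion of this kind. In the range $0<\sigma_i<\min\{1,\min_j(\gamma_{j,i}+\epsilon_j)\}$ of \cite{HLW,HWY}, the array $\rho$ is noncritical and only one monomial contributes, so $D(\rho)=1$.

A counting formula is useful only where it does not vanish, and our main result addresses this point. For $k=(k_j^i)\in\bz^{m\times(n-1)}$, let $(T_k)$ be the system \eqref{toda} with each $\gamma_j^i$ replaced by $\gamma_j^i+k_j^i$, and let $\rho^k$ be its exponents. We call $k$ \emph{admissible} if the new strengths satisfy the inequalities in \eqref{toda}. All the $\rho^k$ have the same unitary tuples.

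\begin{theorem}\label{thm-main}
Assume that $\rho$ is regular, for instance generic. The following are equivalent.
\begin{enumerate}
\item There is a unitary tuple for $\rho$.
\item The system $(T_k)$ has a solution for some admissible $k$.
\item There is a nonzero polynomial $Q$ of degree exactly $d$, independent of the positions of the sources, such that $(T_k)$ has a solution for every admissible $k$ with $Q(k)\neq0$.
\end{enumerate}
If $\rho$ is generic, one can take $Q(k)=D(\rho^k)$. Among the admissible $k$ with $\|k\|\leq R$, the proportion for which $(T_k)$ is solvable is $1-O(1/R)$ if {\rm(1)} holds, and $0$ otherwise.
\end{theorem}

As far as we know, this is new already for $SU(3)$ with three sources. Exceptions do occur (Remark \ref{rem-exc}), and in general we do not decide solvability on the hypersurface $Q=0$. For monodromy that is rigid in the sense of Katz \cite{Katz}, there is no exception.

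\begin{theorem}\label{thm-rigid}
Assume that $\rho$ is regular and that $\rho_{j,b}-\rho_{j,a}\in\bz$ for at least $d$ triples $(j,a,b)$ with $a<b$. Then \eqref{toda} has a solution if and only if there is a unitary tuple for $\rho$.
\end{theorem}

Now take $(P_1,P_2,P_3)=(0,1,\infty)$, so that $d=\binom{n-1}2$. For $\tau\in\br$ put
\begin{equation}\label{ab}
a_i=\rho_{1,i},\qquad b_i=\tau-\rho_{3,i}.
\end{equation}
Two lists of $r$ points on the unit circle \emph{interlace} if the $2r$ points are distinct and the two lists alternate. We use the following result of Levelt and of Beukers and Heckman.

\begin{theorem}[{\cite[\S\S3--4]{BH}}]\label{thm-BH}
Given two disjoint lists of $r$ points on the unit circle, there are $A,B\in GL_r(\bc)$ with these eigenvalues and with $\rank(A-B)=1$. Every such pair acts irreducibly. It preserves a positive-definite Hermitian form if and only if the two lists interlace.
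\end{theorem}

Suppose that $n-1$ of the numbers $\rho_{2,i}+\tau$ are integers, and that $a_i-b_l\notin\bz$ for all $i,l$. Apply Theorem \ref{thm-BH} to $A=M_1$ and $B=\ee(\tau)M_1M_2$. Theorem \ref{thm-rigid} then says that \eqref{toda} is solvable if and only if the $\ee(a_i)$ and the $\ee(b_i)$ interlace. The existence theorem of \cite{LNW} is the ``if'' part in the special case
\begin{equation}\label{hyp}
\{\rho_{2,1}+\tau,\dots,\rho_{2,n}+\tau\}=\{0,1,\dots,n-2,\kappa\}\quad\text{for some }\kappa.
\end{equation}
For example, their condition $\gamma_{2,2}=\dots=\gamma_{2,n-1}=0$ is relaxed to $\gamma_{2,2},\dots,\gamma_{2,n-1}\in\bz_{\geq0}$.

It was shown in \cite{LNW} that \eqref{hyp} is necessary for $(z-1)^\tau e^{-U_1}$ to satisfy a hypergeometric equation, and that it is sufficient when $n=3$ and a certain accessory coefficient is real. Our last theorem removes both restrictions and finds all the solutions. For $c\in\br/\bz$, list the $a_i$ and the $b_i$ that lie in the class $c$ in increasing order, with $a_i$ before $b_l$ if they are equal. This gives a word $w_c$ in the letters $\la$ and $\lb$. Let $p_c$ be the integer part of half its length.

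\begin{theorem}\label{thm-class}
Assume \eqref{hyp}, and let $\theta=z\partial_z$. For every solution of \eqref{toda}, the function $(z-1)^\tau e^{-U_1}$ is annihilated by
\begin{equation}\label{L}
\mathcal L=\prod_{i=1}^n(\theta-a_i)-z\prod_{i=1}^n(\theta-b_i).
\end{equation}
A solution exists if and only if one of the following holds.
\begin{enumerate}
\item[(i)] Every nonempty $w_c$ has the form $\la\lb\la\lb\cdots\la\lb$.
\item[(ii)] Every nonempty $w_c$ has the form $\lb\la\lb\la\cdots\lb\la$.
\item[(iii)] Every nonempty $w_c$ is alternating of odd length, and the first letters of these words alternate as $c$ goes around $\br/\bz$.
\end{enumerate}
The solutions are parametrized by an open cell of dimension $\sum_c p_c^2-1$ in cases {\rm(i)} and {\rm(ii)}, and $\sum_c p_c^2$ in case {\rm(iii)}. In particular, there is exactly one solution if and only if the $\ee(a_i)$ and the $\ee(b_i)$ interlace.
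\end{theorem}

Our method is to fix the monodromy first. The Toda system then becomes a linear problem, namely to find a nonzero section of a vector bundle on $\bp^1$. We show that $D(\rho)$ is a Chern number of the space of unitary tuples, whose nonvanishing forces such a section to exist. For $n=2$, related descriptions by line subbundles of stable bundles appear in \cite{LSX,dBP}. The sources of the other techniques are named where they are used.

\section{Toda systems and holomorphic sections}

In this section we reduce \eqref{toda} to a linear problem. The local analysis is essentially known; compare \cite{LWY,LNW,MSSX}.

We start from the classical local description \cite{Dol,JW}. On a simply connected domain without sources, the solutions of the Toda system are exactly the functions given by
\begin{equation}\label{curve}
e^{-U_r}=\big|f\wedge f'\wedge\dots\wedge f^{(r-1)}\big|^2,\qquad 1\leq r\leq n-1,
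\end{equation}
where $f$ is a holomorphic map to $\bc^n$ whose Wronskian has modulus one. The solution determines $f$ up to $U(n)$. We set $U_n=0$, so that \eqref{curve} also holds for $r=n$.

Fix a base point $z_0$ and paths to the $P_j$, giving loops whose product is trivial. A multivalued holomorphic map $f$ on $\bp^1\setminus\{P_1,\dots,P_m\}$ has \emph{monodromy} $(M_j)$ if continuation along the $j$th loop turns $f$ into $M_jf$.

Let $Y$ be the product of $m$ flag manifolds. We view a point $x\in Y$ as a list of orthogonal decompositions $\bc^n=L_{j,1}\oplus\dots\oplus L_{j,n}$ into lines. For a real array $\rho$ with $|\rho|\in\bz$, let $R_j$ act on $L_{j,i}$ by $\rho_{j,i}$, and put
$$
M_j=\ee(R_j),\qquad \Psi_\rho(x)=M_1\cdots M_m\in SU(n),\qquad \widetilde X(\rho)=\Psi_\rho^{-1}(1).
$$
Thus $\widetilde X(\rho)\neq\emptyset$ exactly when a unitary tuple exists. For $x\in\widetilde X(\rho)$, let $H(\rho,x)$ be the vector space of the $f$ with monodromy $(M_j)$ such that $t_j^{-R_j}f$ is holomorphic at $P_j$ for every $j$.

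If $h_1,\dots,h_r$ are holomorphic at $P_j$, then the Wronskian with respect to $z$ satisfies
\begin{equation}\label{wr}
W(t_j^{e_1}h_1,\dots,t_j^{e_r}h_r)=t_j^{e_1+\dots+e_r-\epsilon_j\binom r2}\,h,
\end{equation}
where $h$ is holomorphic and $h(P_j)=\pm\prod_i h_i(P_j)\prod_{a<b}(e_b-e_a)$. Also, by \eqref{rho},
\begin{equation}\label{sum}
\rho_{j,1}+\dots+\rho_{j,r}-\epsilon_j\binom r2=-\gamma_j^r,\qquad 1\leq r\leq n.
\end{equation}

\begin{lemma}\label{lem-basis}
Let $f$ have unitary monodromy, linearly independent components, and at most polynomial growth at $P_j$. Then in a suitable orthonormal basis its components are $t_j^{e_i}h_i$, where $e_1<\dots<e_n$ are real and the $h_i$ are holomorphic and nonzero at $P_j$.
\end{lemma}

\begin{proof}
Decompose the dual of $\bc^n$ into orthogonal eigenspaces for $M_j$. For a nonzero functional $\lambda$ with $\lambda M_j=\ee(c)\lambda$, the function $t_j^{-c}\lambda(f)$ is meromorphic at $P_j$ and not identically zero. Its order defines a complete flag in this eigenspace. Choose orthonormal bases adapted to these flags.
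\end{proof}

\begin{proposition}\label{prop-sec}
Let $\rho$ be the exponents of \eqref{toda}.
\begin{enumerate}
\item Every solution is given by \eqref{curve} with $f\in H(\rho,x)$ for some $x\in\widetilde X(\rho)$. The orders $e_i$ of Lemma \ref{lem-basis} for this $f$ are the $\rho_{j,i}$.
\item Let $0\neq f\in H(\rho,x)$. If the components of $f$ are linearly independent, then a constant multiple of $f$ gives a solution by \eqref{curve}. They are always linearly independent if $\rho$ is regular or noncritical.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose $f$ on the universal cover. By uniqueness its monodromy is unitary, and $|f|^2=e^{-U_1}$ grows polynomially. Take the basis of Lemma \ref{lem-basis} at $P_j$. By \eqref{wr}, the right side of \eqref{curve} is comparable to $|t_j|^{2(e_1+\dots+e_r-\epsilon_j\binom r2)}$. The left side is comparable to $|t_j|^{-2\gamma_j^r}$. Hence $e_i=\rho_{j,i}$ by \eqref{sum}, and the coordinate lines define $x$.

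(2) Let $V'\subset\bc^n$ be the span of the values of $f$, and let $r=\dim V'$. This subspace is invariant under the $M_j$, so $r=n$ if $\rho$ is regular. In general, write $f\wedge\dots\wedge f^{(r-1)}=w\,\omega$, where $\omega$ spans $\bigwedge^rV'$ and $w\not\equiv0$ is a scalar function with constant multipliers. For each $j$, choose an $r$-element set $I_j$ such that $\omega$ has a nonzero component in $\bigwedge_{i\in I_j}L_{j,i}$. By \eqref{wr}, near $P_j$ we have
$$
w=t_j^{\sum_{i\in I_j}\rho_{j,i}-\epsilon_j\binom r2}\,\tilde h_j,\qquad \tilde h_j\text{ holomorphic}.
$$
Since $\sum_j\epsilon_j=s$, the residue theorem for $dw/w$ gives
\begin{equation}\label{fuchs}
s\binom r2-\rho(I)=\sum_j\operatorname{ord}_{P_j}\tilde h_j+\#\{\text{zeros of $w$ away from the sources}\},
\end{equation}
where zeros are counted with multiplicity. If $\rho$ is noncritical, this forces $r=n$.

Suppose $r=n$. Then the left side of \eqref{fuchs} is zero. So $w$ has no zeros and $\tilde h_j(P_j)\neq0$. By \eqref{sum}, $dw/w$ has no poles, so $w$ is a nonzero constant. Scale $f$ so that its Wronskian has modulus one. Then \eqref{curve} defines a single-valued solution away from the sources. Since $\tilde h_j(P_j)\ne0$, the $L_{j,i}$-component of $f$ has order exactly $\rho_{j,i}$. Therefore $U_i=2\gamma_j^i\log|t_j|+O(1)$ by \eqref{wr} and \eqref{sum}. The $e^{u_i}$ are locally in $L^p$ for some $p>1$, and isolated singularities of bounded harmonic functions are removable. Hence \eqref{toda} holds.
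\end{proof}

\section{Existence of solutions by wall-crossing}

In this section we define a Chern number $C(\rho)$, show that it equals $D(\rho)$, and deduce Theorem \ref{thm-exist}. For the induction we allow $n=1$, and arrays with $|\rho|\in\bz$ whose rows need not increase.

Let $\fg=\mathfrak{su}(n)$. At $x\in\widetilde X(\rho)$, the image of $d\Psi_\rho$ is
$$
\sum_j\operatorname{Ad}(M_1\cdots M_{j-1})(1-\operatorname{Ad}M_j)\,\fg.
$$
An element orthogonal to it commutes with $M_1$, then with $M_2$, and so on, and the converse is clear. Thus
\begin{equation}\label{coker}
(\operatorname{im}d\Psi_\rho)^\perp=\{\zeta\in\fg:\ \zeta M_j=M_j\zeta\text{ for all }j\}.
\end{equation}
If $\rho$ is regular, Schur's lemma shows that $1$ is a regular value and that $PU(n)$ acts freely on $\widetilde X(\rho)$. Then $X(\rho)=\widetilde X(\rho)/PU(n)$ is a closed manifold, possibly empty, of dimension $mn(n-1)-2(n^2-1)=2d$. It depends only on $\rho$ modulo integer arrays.

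We orient $Y$ by the complex structure on $TY=\bigoplus_j\bigoplus_{a<b}\Hom(L_{j,a},L_{j,b})$. There is a splitting
\begin{equation}\label{orient}
TY\cong TX(\rho)\oplus\fg\oplus\fg,
\end{equation}
in which the first $\fg$ is tangent to the orbit and the second is mapped identically to $\fg$ by $d\Psi_\rho$. We orient $\fg\oplus\fg$ as $\fg\otimes\bc$, and we orient $X(\rho)$ so that \eqref{orient} has sign $(-1)^{\binom n2}$.

Next we introduce an index bundle. The space $H(\rho,x)$ is $H^0(\bp^1,E)$, where $E=E(\rho,x)$ is the flat bundle with monodromy $(M_j)$, extended over $P_j$ by the frame $t_j^{R_j}$. It has degree $-|\rho|$, and its transition functions depend continuously on $(\rho,x)$. Over a compact set of parameters, choose an integer $l$ so large that $H^1(E(lz_0))=0$ throughout. The spaces $H^0(E(lz_0))$ are the kernels of a continuous family of surjective Fredholm operators, so they form a vector bundle. Taking principal parts at $z_0$ gives a continuous map of $U(n)$-equivariant vector bundles
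\begin{equation}\label{phi}
\phi:H^0(E(lz_0))\longrightarrow H^0(E(lz_0)/E),\qquad \ker\phi=H(\rho,x).
\end{equation}
Let $K_\rho$ be the virtual bundle given by the target minus the source. It is independent of $l$, it is additive when $x$ splits as a direct sum, and its rank is $|\rho|-n$ by Riemann--Roch. Raising $\rho_{j,i}$ by one replaces $E$ by the kernel of a surjection onto $L_{j,i}$ at $P_j$. Hence, for an integer array $k$,
\begin{equation}\label{shift}
K_{\rho+k}=K_\rho+\sum_{j,i}k_{j,i}L_{j,i}.
\end{equation}

The center of $U(n)$ acts on all these bundles by scalar multiplication. So they descend to $X(\rho)$ after tensoring with $L_{1,1}^{-1}$. We denote the resulting class for $K_\rho$ by $\bar K_\rho$, and we put $\ell_{j,i}=c_1(L_{j,i}\otimes L_{1,1}^{-1})$. For regular $\rho\in\cR_n$ the rank of $K_\rho$ is $d-1$, and we define
$$
C(\rho)=\int_{X(\rho)}c_d(\bar K_\rho).
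$$
This is the Thom--Porteous number of \eqref{phi}.

For a virtual bundle $K$, write $c_\xi(K)=\sum_ic_i(K)\xi^{\rank K-i}$, and write $[\xi^{-1}]$ for the coefficient of $\xi^{-1}$. Tensoring with a line bundle replaces $\xi$ by $\xi+c_1$, which does not change $[\xi^{-1}]c_\xi(K)=c_{\rank K+1}(K)$. So any $L_{j,i}$ may replace $L_{1,1}$ in the definition of $C(\rho)$. We also recall that for the bundle of lines $\pi:\bp(N)\to F$ of a complex vector bundle $N$, with $h=c_1(\mathcal O(1))$, one has
\begin{equation}\label{push}
\pi_*(h^i)=[h^{-1}]\ \frac{h^i}{c_h(N)}.
\end{equation}

\begin{lemma}\label{lem-C}
The regular arrays form an open subset of $\cR_n$ on which $C$ is locally constant. For regular $\rho\in\cR_n$ the following hold.
\begin{enumerate}
\item If $C(\rho)\neq0$, then $H(\rho,x)\neq0$ for some $x\in\widetilde X(\rho)$.
\item Exchanging two entries in a row of $\rho$ changes the sign of $C(\rho)$.
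\item On integer arrays $k$ with $|k|=0$, the function $C(\rho+k)$ is a polynomial of degree at most $d$. Its homogeneous part of degree $d$ is
$$
\frac1{d!}\int_{X(\rho)}\Big(\sum_{j,i}k_{j,i}\ell_{j,i}\Big)^d.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
A limit of reducible unitary tuples is reducible, so openness follows from compactness. Over the regular set the $X(\rho)$ are the fibers of a proper submersion, and locally in $\rho$ the class $\bar K$ is defined on the total space. So $C$ is locally constant.

If $\phi$ is everywhere injective, then $\bar K_\rho$ is represented by a vector bundle of rank $d-1$, and its $d$th Chern class vanishes. (For $d=0$, injectivity is impossible.) This proves (1).

Exchanging $L_{j,a}$ and $L_{j,a+1}$ conjugates one summand of $TY$ and permutes the others, so it reverses the orientation. If $\rho_{j,a}$ and $\rho_{j,a+1}$ are exchanged too, then $R_j$ is unchanged, and so are $\Psi$ and $K$. This proves (2).

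Finally, \eqref{shift} gives $C(\rho+k)=\int_{X(\rho)}c(\bar K_\rho)\prod(1+\ell_{j,i})^{k_{j,i}}$, which proves (3).
\end{proof}

\begin{proposition}\label{prop-CD}
For every generic $\rho\in\cR_n$ we have $C(\rho)=D(\rho)$.
\end{proposition}

The cobordism below is the standard one for a varying quotient; see \cite{GK}. The plan of comparing jumps across walls and then using an antisymmetry was used for the parabolic Verlinde formula by Szenes and Trapeznikova \cite{ST}.

\begin{proof}
We use induction on $n$. For $n=1$ both sides equal one. Let $n\geq2$.

Expand all the determinants and geometric series in \eqref{G}. The $r$th height of a term is
\begin{equation}\label{height}
\rho(J^r)-s\binom r2+\beta_r,\qquad \beta_r\in\bz_{\geq0},
\end{equation}
where the selection $J^r$ records the columns assigned to $y_1,\dots,y_r$. Each vector $(\beta_1,\dots,\beta_{n-1})$ occurs for only finitely many terms. Hence $D$ is a finite sum, and it is constant near every noncritical array. So both $C$ and $D$ are constant on the chambers cut out in $\cR_n$ by the walls $\rho(I)\in\bz$.

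Two selections define parallel walls only if they are equal or complementary. No wall is parallel to a hyperplane $\rho_{j,a}=\rho_{j,b}$. Thus, on the common face of two adjacent chambers, we can choose a point $\rho^0$ such that $\rho^0(J)\in\bz$ only for one selection $J=I$ and its complement $I^c$, and no two entries in a row are congruent modulo $\bz$. Let $r'$ and $r''$ be the sizes of $I$ and $I^c$. The corresponding subarrays $\rho'$ and $\rho''$ of $\rho^0$ are generic. Take a short segment $\rho^t$, $|t|\leq\delta$, with $\rho^t(I)=\rho^0(I)+t$. Let $\sgn I$ be $-1$ raised to the number of triples $(j,a,b)$ with $a\in I_j$, $b\notin I_j$ and $a>b$.

In variables $y'=(y'_1,\dots,y'_{r'})$ and $y''=(y''_1,\dots,y''_{r''})$, put
$$
\Pi(y',y'')=\prod_{a,b}(y''_b-y'_a)^{-s}.
$$
Let $\sum_\nu \pi_\nu\, (y')^{\nu'}(y'')^{\nu''}$ be its expansion in powers of the $y'_a/y''_b$, and set
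\begin{equation}\label{S}
S_\infty=\sum_{\nu:\ \rho'+\nu'\in\cR_{r'}}\pi_\nu\,D(\rho'+\nu')\,D(\rho''+\nu'').
\end{equation}
Here $\nu'$ and $\nu''$ are added to the first rows. The sum is finite, and $\rho''+\nu''\in\cR_{r''}$ in each term because $|\nu'|+|\nu''|=-sr'r''$. Define $S_0$ in the same way from the expansion in powers of the $y''_b/y'_a$. We claim that
\begin{equation}\label{jump}
D(\rho^\delta)-D(\rho^{-\delta})=(\sgn I)(S_0-S_\infty)=C(\rho^\delta)-C(\rho^{-\delta}).
\end{equation}

\smallskip
\emph{Step 1: the jump of $D$.}
By \eqref{height}, the contribution of a term can change only if $J^{r'}=I$ and its $r'$th height vanishes at $t=0$, or if $J^{r''}=I^c$ and its $r''$th height vanishes at $t=0$. These cases exclude each other, since the $J^r$ are nested. Terms of the first kind can count only for $t<0$, and terms of the second kind only for $t>0$.

Write $y=(y',y'')$. By the Laplace expansion, the terms with $J^{r'}=I$ add up at $t=0$ to
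$$
(\sgn I)\,\Pi\, G_{\rho'}(y')G_{\rho''}(y'')=(\sgn I)\sum_\nu\pi_\nu\, G_{\rho'+\nu'}(y')G_{\rho''+\nu''}(y'').
$$
The equality holds because the expansion of $\Pi$ is symmetric in $y'$ and in $y''$, so it can be moved inside the two determinants with $j=1$. The $r'$th height vanishes exactly when $\rho'+\nu'\in\cR_{r'}$. The other heights are then those of the two factors. So the terms of the first kind contribute $(\sgn I)S_\infty$ for $t<0$.

For the second kind, write $y=(y'',y')$. We have $\sgn I^c=(-1)^{mr'r''}\sgn I$, and the mixed factor of \eqref{G} is now $(-1)^{sr'r''}\Pi$, expanded in the $y''_b/y'_a$. Since $m\equiv s \pmod 2$, these terms contribute $(\sgn I)S_0$ for $t>0$. This proves the first equality in \eqref{jump}.

\smallskip
\emph{Step 2: a cobordism.}
Put $\Psi(t,x)=\Psi_{\rho^t}(x)$ and $Z=\Psi^{-1}(1)\subset[-\delta,\delta]\times Y$. At a reducible point of $Z$ we have $t=0$ and
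$$
\bc^n=V'\oplus V'',\qquad V'=\bigoplus_{i\in I_j}L_{j,i},\quad V''=\bigoplus_{i\notin I_j}L_{j,i}\quad\text{for every }j.
$$
The two summands are irreducible, and they are not isomorphic because $M_1$ has simple spectrum. The reducible locus modulo $U(n)$ is $F=X(\rho')\times X(\rho'')$.

At such a point, decompose
$$
\fg=\mathfrak{su}(V')\oplus\mathfrak{su}(V'')\oplus\br\zeta\oplus\fm.
$$
Here $\zeta$ is $\ii/r'$ on $V'$ and $-\ii/r''$ on $V''$, and the off-diagonal part $\fm$ is identified with $\Hom(V',V'')$. The space \eqref{coker} is $\br\zeta$. The matrix $d\Psi(\partial_t)$ is block diagonal with trace $2\pi\ii$ on $V'$, so its $\zeta$-component is $2\pi\zeta$. Therefore $\Psi$ is a submersion along $Z$, and $Z$ is a compact manifold with boundary.

Similarly $TY=TY'\oplus TY''\oplus\fm^{\oplus m}$, where $Y'$ and $Y''$ belong to $V'$ and $V''$. For the complex orientations, this identification has sign $\sgn I$. The infinitesimal action and $d\Psi$ give a complex
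$$
\fm\longrightarrow\fm^{\oplus m}\longrightarrow\fm
$$
whose first map is injective and whose second is surjective. Both maps are complex linear, since they commute with $\zeta$, which acts on $\fm$ by $-\ii(1/r'+1/r'')$. The $\zeta$-invariant part of $TZ$ is $T\widetilde X(\rho')\oplus T\widetilde X(\rho'')$. Hence the middle cohomology $N$ of this complex is the normal bundle of the reducible locus in $Z$. In equivariant $K$-theory, $N=s\Hom(V',V'')$.

Let $L'$ and $L''$ be the lines playing the role of $L_{1,1}$ for $\rho'$ and $\rho''$. Then $\bar N=N\otimes L'\otimes(L'')^{-1}$ descends to $F$. Remove a small invariant tubular neighborhood of the reducible locus from $Z$, and divide by $PU(n)$. We get a compact manifold $\bar Z$ whose boundary consists of $X(\rho^{\delta})$, $X(\rho^{-\delta})$ and $\bp(\bar N)$.

Orient $\bar Z$ by the rule \eqref{orient}, with $\br\partial_t\oplus TY$ in place of $TY$. The first two boundary pieces are then $X(\rho^\delta)-X(\rho^{-\delta})$. For the third, note that the orientations of $\fm\otimes\bc$ and $\fm\oplus\fm$ differ by $(-1)^{r'r''}$. This cancels the sign $(-1)^{\binom n2-\binom{r'}2-\binom{r''}2}$ coming from our conventions. At a small $v\in N\setminus0$, the two copies of $\zeta$ in \eqref{orient} point along $-\ii v$ and $\partial_t$. So, as oriented frames,
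$$
(T\bar Z,\ -\ii v,\ \partial_t)=(\sgn I)\,(\partial_t,\ v,\ \ii v,\ T\bp(\bar N)).
$$
That is, $T\bar Z=(\sgn I)(-v,T\bp(\bar N))$. The outward normal is $-v$, so
\begin{equation}\label{bdry}
\partial\bar Z=X(\rho^\delta)-X(\rho^{-\delta})+(\sgn I)\,\bp(\bar N).
\end{equation}

\smallskip
\emph{Step 3: the jump of $C$.}
On $\bp(\bar N)$ we have $L''\otimes(L')^{-1}=\mathcal O(1)$. By additivity, $K\otimes(L')^{-1}=\bar K_{\rho'}+\bar K_{\rho''}\otimes\mathcal O(1)$ there. Let $\ell'_{1,a}$ and $\ell''_{1,b}$ be the classes $\ell$ of the two factors of $F$. Substitute $y'_a=\xi+\ell'_{1,a}$ and $y''_b=\eta+\ell''_{1,b}$, so that $\Pi(y',y'')=1/c_{\eta-\xi}(\bar N)$. Define
$$
\Phi(\xi,\eta)=\int_Fc_\xi(\bar K_{\rho'})\,c_\eta(\bar K_{\rho''})\,\Pi(y',y'').
$$
This is a rational function with poles only along $\xi=0$, $\eta=0$ and $\xi=\eta$. It is homogeneous of degree $(d-1)-sr'r''-\frac12\dim F=-2$. By \eqref{push},
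$$
\int_{\bp(\bar N)}c_d(\bar K)=[\xi^{-1}]\operatorname*{Res}_{h=0}\Phi(\xi,\xi+h)=\operatorname*{Res}_{\eta=1}\Phi(1,\eta).
$$
By the residue theorem, this is the coefficient of $\eta^{-1}$ in the expansion of $\Phi(1,\eta)$ at $\infty$, minus the same coefficient at $0$.

To expand at $\infty$, use $\Pi=\sum\pi_\nu(y')^{\nu'}(y'')^{\nu''}$. By \eqref{shift}, $c_\xi(\bar K_{\rho'})(y')^{\nu'}=c_\xi(\bar K_{\rho'+\nu'})$, and likewise for $\rho''$. The integral of $c_\eta(\bar K_{\rho''+\nu''})$ over $X(\rho'')$ is a multiple of $\eta^{|\rho''+\nu''|-s\binom{r''}2-1}$. So the coefficient of $\eta^{-1}$ is the sum \eqref{S} with $C$ in place of $D$. By induction it equals $S_\infty$. In the same way the coefficient at $0$ is $S_0$. Since $c_d(\bar K)$ is defined on $\bar Z$, its integral over \eqref{bdry} is zero. This gives the second equality in \eqref{jump}.

\smallskip
\emph{Step 4: conclusion.}
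By \eqref{jump}, $C-D$ has the same value on all chambers. Exchanging two entries of a row changes the sign of $D$ by \eqref{G}, and the sign of $C$ by Lemma \ref{lem-C}. So this value is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-exist}]
Take generic arrays $\rho^{(p)}\in\cR_n$ converging to $\rho$. Since $D$ is constant near the noncritical array $\rho$, Proposition \ref{prop-CD} gives $C(\rho^{(p)})=D(\rho)\neq0$ for large $p$. By Lemma \ref{lem-C}, $H(\rho^{(p)},x^{(p)})\neq0$ for some $x^{(p)}$. A subsequence of the $x^{(p)}$ converges to a point $x\in\widetilde X(\rho)$. The set where \eqref{phi} is not injective is closed, so $H(\rho,x)\neq0$. Proposition \ref{prop-sec}(2) now gives a solution.
\end{proof}

\section{Sufficiency of unitary monodromy by the diagonal class}

To prove Theorems \ref{thm-main} and \ref{thm-rigid}, we must show that the leading part in Lemma \ref{lem-C}(3) is not zero. We use the expression of the diagonal of a moduli space as a Chern class, due to Ellingsrud and Str{\o}mme \cite{ES} and Beauville \cite{Bea}. The doubled class below is modeled on the work of Markman \cite{Mar}; see also \cite{MN}.

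\begin{proposition}\label{prop-top}
Let $\rho\in\cR_n$ be regular with $X=X(\rho)\neq\emptyset$. Then $\int_X(\sum k_{j,i}\ell_{j,i})^d\neq0$ for some integer array $k$ all of whose rows have sum zero.
\end{proposition}

\begin{proof}
A small change of $\rho$ changes neither $X$ nor the $\ell_{j,i}$, up to diffeomorphism. So we may assume that $\rho$ is generic and rational, and that the entries of each row are distinct modulo $\bz$.

We use the Mehta--Seshadri theorem \cite{MS}; see also \cite{Biq,Bel}. It identifies $X$ with the moduli space of stable parabolic bundles of rank $n$ and parabolic degree zero on $\bp^1$, with complete flags at the $P_j$ and with the fractional parts $\{\rho_{j,i}\}$ as weights. The point $x$ corresponds to $E(\{\rho\},x)$, and the graded pieces of the flags are the $L_{j,i}$. As the weights are generic, this space is smooth and projective of complex dimension $d$, and it carries a universal bundle $\cE$ \cite{BY}. Stable bundles are simple, so $\cE$ and our continuous family $E(\{\rho\},x)\otimes L_{1,1}^{-1}$ differ by a line bundle on $X$. We may therefore normalize $\cE$ so that its graded pieces have first Chern classes $\ell_{j,i}$.

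Let $\Lambda\subset H^*(X;\bq)$ be the subalgebra generated by the $\ell_{j,i}$. With $\omega$ the point class of $\bp^1$, write
$$
\ch\cE=u+v\,\omega,\qquad u=\sum_ie^{\ell_{1,i}}\in\Lambda,\quad v\in H^{\rm even}(X;\bq).
$$
On $\bp^1\times X\times X$, consider the sheaf of flag-preserving maps $\cE_1\to\cE_2$, where the subscripts refer to the two copies of $X$. Its derived direct image on $X\times X$ is represented by a map of vector bundles $A^0\to A^1$. The fiberwise kernel is the space of parabolic homomorphisms. By stability, it is zero off the diagonal and is spanned by the identity on the diagonal.

Put $\Theta=A^1-A^0$. The quotient of $\Hom(\cE_1,\cE_2)$ by the flag-preserving maps is supported at the $P_j$. At each of them it is filtered by $\binom n2$ line bundles of maps between graded pieces. Hence $\rank\Theta=m\binom n2-n^2=d-1$, and Grothendieck--Riemann--Roch gives
\begin{equation}\label{chT}
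\ch\Theta\equiv v^\vee\otimes u-u^\vee\otimes v\pmod{\Lambda\otimes\Lambda}.
\end{equation}
Here $\vee$ acts on $H^{2i}$ by $(-1)^i$.

The map $A^0\to A^1$ defines a section of $A^1\otimes\mathcal O(1)$ on $\bp(A^0)$. Its zero set is a copy of the diagonal and has the expected dimension $d$. So the Euler class is a combination of the components of this set with positive coefficients. On this set $\mathcal O(-1)$ is trivialized by the identity map. Multiplying the Euler class by $h^i$ and applying \eqref{push}, we obtain
\begin{equation}\label{diag}
c_d(\Theta)=\sum_\alpha n_\alpha[\Delta_{X_\alpha}],\quad n_\alpha>0,\qquad c_{d+i}(\Theta)=0\quad(i>0),
\end{equation}
where the $X_\alpha$ are the components of $X$. By \eqref{chT}, each $[\Delta_{X_\alpha}]$ lies in $H^{\rm even}\otimes H^{\rm even}$. Since the diagonal acts as the identity on cohomology, $X_\alpha$ has no odd rational cohomology. In particular $\chi(X_\alpha)>0$.

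Let $\Theta'$ be the dual of the pullback of $\Theta$ by the exchange of the two factors. Exchanging the factors and dualizing changes the sign of the right side of \eqref{chT}. So the Chern character of $\Theta+\Theta'$ lies in $\Lambda\otimes\Lambda$, and hence so do its Chern classes. On the other hand, \eqref{diag} gives
$$
\int_{X\times X}c_{2d}(\Theta+\Theta')=(-1)^d\sum_\alpha n_\alpha^2\,\chi(X_\alpha)\neq0.
$$
This holds for our orientation as well as for the complex one, because both induce the same orientation of $X_\alpha\times X_\alpha$. It follows that $\int_X$ is nonzero on some homogeneous polynomial of degree $d$ in the $\ell_{j,i}$.

Such polynomials are spanned by $d$th powers of linear forms. So $\int_X(\sum k_{j,i}\ell_{j,i})^d\neq0$ for some rational array $k$. Since $\ell_{1,1}=0$, we may assume $|k|=0$. The class $\sum_i\ell_{j,i}$ does not depend on $j$. Hence subtracting from each row of $k$ its average does not change $\sum k_{j,i}\ell_{j,i}$. Clearing denominators finishes the proof.
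\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By \eqref{rho}, the map $k\mapsto\rho^k-\rho$ is a linear bijection from $\bz^{m\times(n-1)}$ onto the integer arrays with zero row sums. In particular every $\rho^k$ is regular, and (2) implies (1) by Proposition \ref{prop-sec}(1).

Assume (1), and put $Q(k)=C(\rho^k)$. By Lemma \ref{lem-C}(3) and Proposition \ref{prop-top}, this is a nonzero polynomial of degree exactly $d$. If $k$ is admissible and $Q(k)\neq0$, then $(T_k)$ is solvable by Lemma \ref{lem-C}(1) and Proposition \ref{prop-sec}(2). Choose a generic $\rho^*\in\cR_n$ joined to $\rho$ by a segment of regular arrays, with $\rho^*=\rho$ if $\rho$ is generic. Then $Q(k)=D(\rho^k+\rho^*-\rho)$ by Proposition \ref{prop-CD}, so $Q$ does not depend on the $P_j$. This proves (3).

The admissible $k$ are the lattice points in a translate of a nonempty open cone. So the number of them with $\|k\|\leq R$ is comparable to $R^{m(n-1)}$. A nonzero polynomial has only $O(R^{m(n-1)-1})$ integer zeros in this ball. This shows that (3) implies (2), and it proves the last assertion.
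\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rigid}]
Necessity is Proposition \ref{prop-sec}(1). Conversely, suppose that a unitary tuple exists. Then $C(\rho+k)$ is a nonzero polynomial of degree $d$ on the integer arrays with $|k|=0$. For each triple with $\rho_{j,b}-\rho_{j,a}\in\bz$, consider the hyperplane
$$
\rho_{j,b}+k_{j,b}-\rho_{j,a}-k_{j,a}=0.
$$
Its lattice points are Zariski dense in it, and the polynomial vanishes at them by Lemma \ref{lem-C}(2). These hyperplanes are distinct, and there are at least $d$ of them. Hence there are exactly $d$, and
$$
C(\rho+k)=c\prod_{(j,a,b)}(\rho_{j,b}+k_{j,b}-\rho_{j,a}-k_{j,a}),\qquad c\neq0,
$$
where the product runs over these triples. The rows of $\rho$ increase strictly, so $C(\rho)\neq0$. Lemma \ref{lem-C}(1) and Proposition \ref{prop-sec}(2) give a solution.
\end{proof}

\begin{remark}\label{rem-exc}
The exceptional set in Theorem \ref{thm-main} cannot be dropped. Let $n=m=3$, and let the $j$th row of $\rho$ be $(\epsilon_j-\delta,\epsilon_j,\epsilon_j+\delta)$ with $\delta>0$ small. By continuity, there are two rotations of $\br^3$ by the angle $2\pi\delta$, with different axes, whose product is again such a rotation. They give an irreducible unitary tuple. By \eqref{coker}, all nearby generic exponents also have unitary tuples. But $\sigma_1$ is close to $3\delta-1<0$, so there is no solution.
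\end{remark}

\section{Classification for hypergeometric Toda systems}

In this section $(P_1,P_2,P_3)=(0,1,\infty)$ and \eqref{hyp} holds. Then $\kappa\notin\{0,\dots,n-2\}$, and the Fuchs relation reads
\begin{equation}\label{kappa}
\kappa=n-1+\sum_ib_i-\sum_ia_i.
\end{equation}
Write \eqref{L} as $\mathcal L=p(\theta)-zq(\theta)$. Its exponents are the $a_i$ at $0$, the $-b_i$ at $\infty$, and $0,\dots,n-2,\kappa$ at $1$. Let $V$ be its space of solutions near $z_0$, and let $A$ and $T$ be the monodromy operators at $0$ and $1$. The eigenvalues of $A$ are the $\ee(a_i)$, and those of $B=AT$ are the $\ee(b_i)$.

Unitary monodromy excludes logarithms at $z=1$. Combined with the classical characterization of hypergeometric equations (cf.\ \cite[\S2]{BH}), this replaces the Pohozaev identity used in \cite{LNW}.

\begin{proposition}\label{prop-hyp}
Every solution of \eqref{toda} satisfies $\mathcal L\big((z-1)^\tau e^{-U_1}\big)=0$. The solutions correspond bijectively to the invariant positive-definite Hermitian forms on $V$, taken up to positive scalars.
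\end{proposition}

\begin{proof}
Given a solution, take $f$ as in Proposition \ref{prop-sec}(1) and put $g=(z-1)^\tau f$. The components of $g$ form a basis of solutions of an equation
$$
g^{(n)}+\varrho_1g^{(n-1)}+\dots+\varrho_ng=0
$$
whose coefficients are holomorphic on $\bc\setminus\{0,1\}$. It is Fuchsian because $g$ grows polynomially. By Lemma \ref{lem-basis} and \eqref{hyp}, it has solutions holomorphic at $1$ of orders $0,\dots,n-2$. Their Wronskian does not vanish at $1$. Inserting them gives $n-1$ linear equations for $\varrho_2,\dots,\varrho_n$. Since $\varrho_1$ has at most a simple pole at $1$, Cramer's rule shows the same for every $\varrho_i$.

Thus $(1-z)z^i\varrho_i$ is entire and $O(|z|)$, so it is a polynomial of degree at most one. After multiplication by $(1-z)z^n$, the operator has the form $\tilde p(\theta)-z\tilde q(\theta)$ with $\tilde p$ and $\tilde q$ monic of degree $n$. The exponents at $0$ and $\infty$ give $\tilde p=p$ and $\tilde q=q$. So $\mathcal L$ annihilates the $g_i$, and hence also $(z-1)^\tau e^{-U_1}=\sum\bar f_ig_i$. Declaring the $g_i$ orthonormal defines an invariant form on $V$.

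Conversely, let $g$ be an orthonormal basis for an invariant form. Then $f=(z-1)^{-\tau}g$ has unitary monodromy. Its orders in Lemma \ref{lem-basis} must be the exponents of its differential equation, which are the $\rho_{j,i}$. So $f\in H(\rho,x)$ for some $x$, and Proposition \ref{prop-sec}(2) gives a solution. The two constructions are inverse to each other.
\end{proof}

It remains to decide when $V$ is unitary, allowing integer differences $a_i-b_l$. For the related question of algebraicity with such differences, see \cite{FY}. Let $p_c^+$ and $p_c^-$ be the numbers of occurrences of $\la\lb$ and of $\lb\la$ as consecutive letters in $w_c$. Let $S_c\subset V$ consist of the solutions that are finite sums $\sum_{x\in c}g_xz^x$.

\begin{lemma}\label{lem-words}
We have $\dim S_c=p_c^+$. The dual representation $V^*$ is the monodromy of an operator of the form \eqref{L} whose word in the class $-c$ is $w_c$ reversed, and for which $\kappa$ is replaced by $n-2-\kappa$.
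\end{lemma}

\begin{proof}
The equation is the recurrence $p(x)g_x=q(x-1)g_{x-1}$. Cut the class $c$ into intervals, just before each root of $p$ and just after each root of $q$. The recurrence does not link different intervals. Inside an interval, it makes all the $g_x$ nonzero multiples of any one of them. The relations at the two ends of a finite interval allow a nonzero solution exactly when the interval starts at a root of $p$ and ends at a root of $q$. These intervals correspond to the occurrences of $\la\lb$.

The adjoint of $\mathcal L$ with respect to $dz/z$ is $p(-\theta)-zq(-\theta-1)$, and its monodromy is $V^*$. Its parameters are $-a_i$ and $-b_i-1$. The second assertion follows from this and \eqref{kappa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-class}]
Let $\chi_c$ be the character with $A=\ee(c)$ and $T=1$. If $g\in V$ is holomorphic at $1$ and $Ag=\ee(c)g$, then $z^{-x}g$ is a Laurent polynomial for $x\in c$, so $g\in S_c$.

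By \eqref{kappa}, condition (i) implies that $\kappa$ is an integer $\geq n-1$, and (ii) implies that $\kappa$ is an integer $\leq-1$. Condition (iii) implies $\kappa\notin\bz$. Indeed, modulo $\bz$, $\kappa$ is then the total length of the arcs leading from each word starting with $\la$ to the next word, and this length lies in $(0,1)$. We treat the three ranges of $\kappa$ in turn.

Let $\kappa\geq n-1$ be an integer. Then $T$ is unipotent. If $V$ is unitary, then $T=1$, all solutions are holomorphic at $1$, and $A$ is diagonalizable. So $V=\bigoplus S_c$. Conversely, this decomposition makes $V$ a sum of unitary characters. By Lemma \ref{lem-words}, it holds exactly when $\sum p_c^+=n$, which is (i). If $\kappa\leq-1$ is an integer, the same argument applied to $V^*$ gives (ii). In both cases a unitary $V$ equals $\bigoplus\chi_c^{\oplus p_c}$.

Now let $\kappa\notin\bz$. By \cite[Proposition 2.8]{BH}, the solutions holomorphic at $1$ form a hyperplane in $V$. The remaining eigenvalue of $T$ is $\ee(\kappa)\neq1$. So $T-1$ has rank one, and its kernel is this hyperplane. Lemma \ref{lem-words} gives
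\begin{equation}\label{homs}
\dim\Hom(\chi_c,V)=p_c^+,\qquad \dim\Hom(V,\chi_c)=p_c^-.
\end{equation}

Suppose that $V$ is unitary. It is then a direct sum of irreducibles. On exactly one of them, say $V_0$, we have $T\neq1$, and the others are characters $\chi_c$. By \eqref{homs}, $\chi_c$ has multiplicity $p_c^+=p_c^-$. We claim that $A$ and $B$ have no common eigenvalue on $V_0$. If $Av=\lambda v$ and $Bw=\lambda w$ for nonzero $v,w\in V_0$, then $\langle(A-B)v,w\rangle=0$. As $A-B$ has rank one, either $(A-B)v=0$ or $(A-B)^*w=0$. Then $v$ or $w$ spans an invariant line in $V_0$ on which $T=1$, a contradiction.

By Theorem \ref{thm-BH}, the spectra of $A$ and $B$ on $V_0$ interlace. So $w_c$ consists of $p_c^+$ copies of each letter and at most one more letter, which comes from $V_0$. It also has $2p_c^+$ changes of letter. If it is nonempty, it must be alternating of length $2p_c^++1$, and it starts with the extra letter. This proves (iii).

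Conversely, assume (iii). Then $p_c^+=p_c^-=p_c$. Put $S=\bigoplus S_c$ and $r=n-\sum p_c\geq1$. On the $r$-dimensional space $V/S$ the spectra of $A$ and $B$ interlace. So $V/S$ is irreducible and unitary by Theorem \ref{thm-BH}. By \eqref{homs} there is a surjection $V\to\bigoplus\chi_c^{\oplus p_c}$. Its kernel $V_0$ has dimension $r$. It contains the eigenvector of $T$ for $\ee(\kappa)$, which is not in $S$. Hence $V_0\to V/S$ is nonzero, and so it is an isomorphism. Therefore $V=V_0\oplus S$ is unitary.

Finally, by Schur's lemma, an invariant positive-definite form consists of a positive-definite Hermitian $p_c\times p_c$ matrix for each $c$, together with one positive scalar for $V_0$ in case (iii). Dividing by the overall scale and applying Proposition \ref{prop-hyp} gives the stated cells. In cases (i) and (ii) the dimension is positive, since $\sum p_c=n\geq2$. In case (iii) it is zero exactly when all the $p_c$ vanish, which is the interlacing condition.
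\end{proof}

\end{document}
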